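\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Aff}{\mathrm{Aff}}

\begin{document}

\title{The $C^*$-algebras of Cantor minimal systems of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the $C^*$-algebras $C(X)\rtimes G$ of free minimal actions of countable amenable groups on the Cantor set. They are exactly the unital simple separable nuclear $\cZ$-stable stably finite $C^*$-algebras of real rank zero that satisfy the UCT. We show that one torsion-free elementary amenable group produces all of them. In particular, this group produces every infinite-dimensional unital simple AF algebra. We also show that every nontrivial countable torsion-free amenable group realizes every value of the orbit equivalence invariant of Giordano, Putnam and Skau.
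\end{abstract}
\maketitle

\section{Introduction}
A free ergodic probability measure preserving action of a countably infinite group gives a factor of type $\mathrm{II}_1$. If the group is amenable, this factor is always the hyperfinite one, and even the orbit equivalence relation is unique \cite{CFW}.

Minimal actions on the Cantor set $X$ are much more varied. Herman, Putnam and Skau \cite{HPS} proved that every non-cyclic simple dimension group is the ordered $K_0$-group of a crossed product $C(X)\rtimes\Z$. Giordano, Putnam and Skau \cite{GPS} classified these algebras and the underlying orbit equivalence relations. The classification of orbits was extended to $\Z^n$ in \cite{GMPS}. Nawata \cite{N} defined fundamental groups for uniquely ergodic Cantor minimal $G$-systems and compared them with the fundamental groups \cite{NW} of the crossed products. He pointed out how little was known about these algebras beyond $G=\Z$, where even the classifiability of $C(X)\rtimes\Z^2$ was open.

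That question is now settled. Phillips \cite{Ph} proved real rank zero for $\Z^n$, and Winter \cite{W} obtained classification results for these groups. Kerr \cite{Ke} derived $\cZ$-stability from almost finiteness. Almost finiteness was established by Kerr and Naryshkin \cite{KN} for elementary amenable groups, and by Glasner and Liu \cite{GL} for all amenable groups. Hence the crossed product of a free minimal Cantor action of an amenable group is determined by $K$-theory and traces.

The remaining problem is to say which algebras occur; see \cite{STW} for realization problems of this kind. The familiar groups impose restrictions. For $\Z$, the group $K_0$ is torsion-free and $K_1=\Z$. For $\Z^2$, torsion can appear in $K_0$ \cite{Ma}, but $K_1$ never vanishes. A finite subgroup of order $m$ makes the class of the unit divisible by $m$. More is known if one leaves group actions. Putnam \cite{Pu} constructed minimal \'etale equivalence relations on the Cantor set with prescribed torsion-free $K$-theory, and Li \cite{Li} found twisted groupoid models for all classifiable algebras. Deeley, Putnam and Strung \cite{DPS} realized many invariants by homeomorphisms of other spaces and by orbit-breaking subalgebras.

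In this paper we solve the problem for the Cantor set. We show that the crossed products of free minimal Cantor actions of amenable groups are precisely the unital stably finite classifiable $C^*$-algebras of real rank zero, and that \emph{a single torsion-free elementary amenable group $G_\infty$ gives all of them} (Theorem \ref{thm:main}). There is no restriction on $K_1$, on the torsion of $K_0$, on the position of the unit, or on the simplex of traces.

We deduce this from a realization theorem for the homology and the invariant measures of Cantor minimal systems (Theorem \ref{thm:real}). That theorem also shows that every nontrivial countable torsion-free amenable group realizes every value of the orbit equivalence invariant of \cite{GPS} (Corollary \ref{cor:oe}). In particular it realizes every metrizable Choquet simplex; compare \cite{Do} and \cite{CC}. We make no claim that the resulting actions are orbit equivalent to $\Z$-actions.

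The proof has three parts. We first build a connected, non-minimal $G$-space that carries $K_1$, the torsion of $K_0$ and the divisibility of the unit. We then pass to a zero-dimensional cover. This keeps the homology in positive degrees, and the new classes in degree zero can be changed at will by local modifications. Finally we use such modifications to obtain a minimal system with exactly the required group of coinvariants.

Several ideas are borrowed. The homotopies are those of Poirier and Salo \cite{PS}, and $G_\infty$ is a binate group in the sense of Berrick \cite{Be}. Filling F{\o}lner tiles with prescribed statistics is standard in the realization of simplices, and the last step is an Elliott intertwining. We also recall an announcement by J.~Wu of a crossed product model for the Jiang--Su algebra on a connected space, which is not used here. Section \ref{sec:ex} contains examples, including computations of fundamental groups.

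\section{Cantor minimal systems}
In this section $G$ is a countably infinite amenable group. A \emph{$G$-space} is a nonempty compact metrizable space with a $G$-action. We write $M(X)$ for the set of invariant probability measures on $X$. If $X$ is zero-dimensional, put
$$H_k(X)=H_k(G;C(X,\Z)).$$
These groups turn inverse limits into direct limits. We write $[\xi]\in H_0(X)$ for the class of a function $\xi$, $[U]$ for the class of a clopen set $U$, and $\mu(b)$ for the integral of $b\in H_0(X)$. The orbit equivalence invariant $D_m$ of \cite{GPS, GMPS} is $H_0(X)$ modulo the classes that vanish on $M(X)$. It is ordered by the classes of nonnegative functions and has order unit $[1]$.

A \emph{system of towers} consists of finitely many clopen sets $V_i$ and finite sets $S_i\subset G$, called \emph{shapes}, such that the \emph{levels} $h^{-1}V_i$ $(h\in S_i)$ are pairwise disjoint. For each $x\in X$, the sets $gS_i$ with $g^{-1}x\in V_i$ are then pairwise disjoint. We call them the \emph{tiles} of $x$. A \emph{castle} is a system of towers whose levels cover $X$.

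\begin{thm}[\cite{KN}, \cite{GL}, and Theorem 10.2 in \cite{Ke}]\label{thm:castle}
Let $X$ be a free zero-dimensional $G$-space. For every finite $F\subset G$ and $\varepsilon>0$ there is a castle with $|S_iF\setminus S_i|<\varepsilon|S_i|$ for all $i$.
\end{thm}

For elementary amenable groups, and so for $G_\infty$, the paper \cite{GL} is not needed. The shapes can be taken arbitrarily large. By splitting the sets $V_i$, we can make any finitely many locally constant functions constant on levels.

\begin{lem}\label{lem:round}
Let $X$ be a free zero-dimensional $G$-space and $\varepsilon>0$. All inequalities below are meant for every $\mu\in M(X)$.

(i) If $V$ is clopen and $(p_a)$ is a finite probability vector, there is a clopen partition $(V_a)$ of $V$ with $|\mu(V_a)-p_a\mu(V)|<\varepsilon$.

(ii) If $\xi:X\to\R$ is locally constant, there is $\xi'\in C(X,\Z)$ with $|\mu(\xi)-\mu(\xi')|<\varepsilon$.

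(iii) If $b\in H_0(X)$ and $V^\pm$ are clopen sets with $|\mu(b)|<\varepsilon<\mu(V^\pm)$, then $b=[U^+]-[U^-]$ for some clopen sets $U^\pm\subset V^\pm$.

(iv) If $b\in H_0(X)$ and $\mu(b)>0$, then $b$ is the class of a nonnegative function.
\end{lem}
\begin{proof}
Take a castle with shapes larger than $1/\varepsilon$ such that the data are constant on levels. For (i), distribute the levels of each tower that lie in $V$ among the indices $a$, with error less than one level for each $a$. For (ii), round the sum of $\xi$ along each tower and put the result on one level.

A strict inequality between integrals that holds on all of $M(X)$ also holds for averages over sufficiently invariant shapes. So in (iii) we may assume that $b=\sum_i n_i[V_i]$ with $|n_i|<\varepsilon|S_i|$, and that each of $V^\pm$ contains more than $\varepsilon|S_i|$ levels of the $i$th tower. Put $|n_i|$ of these levels into $U^+$ or $U^-$, according to the sign of $n_i$. In (iv) we may assume in the same way that all $n_i$ are positive.
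\end{proof}

Let $E=\{0,1\}^G$ be the full shift, with fixed points $\mathbf 0$ and $\mathbf 1$. A \emph{homotopy} from $f$ to $f':X\to X'$ is an equivariant continuous map $X\times E\to X'$ that restricts to $f$ at $\mathbf 0$ and to $f'$ at $\mathbf 1$. Two maps are \emph{homotopic} if a finite chain of homotopies joins them.

\begin{lem}\label{lem:homotopy}
Suppose that $G$ is torsion-free and that $f,f':X\to X'$ are homotopic maps of zero-dimensional $G$-spaces. Then $f^*=f'^*$ on $H_k(X')$ for $k\geq1$. Moreover $f^*b=f'^*b$ if $b\in H_0(X')$ has a nonzero multiple in $\Z[1]$.
\end{lem}
\begin{proof}
The products of coordinate functions over finite subsets of $G$ form a basis of $C(E,\Z)$, and $G$ permutes the nonempty finite subsets freely. So $C(X\times E,\Z)$ is the direct sum of $C(X,\Z)$ and of a module induced from a torsion-free abelian group. The second summand has no higher homology, and its $H_0$ is torsion-free. Hence the pullback to $X\times E$ of each class in the statement comes from $X$. It therefore has the same restriction to both ends.
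\end{proof}

We call a $C^*$-algebra \emph{classifiable} if it is unital, simple, separable, nuclear and $\cZ$-stable and satisfies the UCT. We use the following known results.

\begin{thm}\label{thm:known}
(i) A classifiable algebra $A$ is determined up to isomorphism by $K_0(A)$, $[1]$, $K_1(A)$, the trace simplex $T(A)$ and the pairing $K_0(A)\to\Aff(T(A))$ \cite{GLN, EGLN, TWW, CETWW}. If $A$ is stably finite, it has real rank zero if and only if this pairing has dense range \cite{Ro}.

(ii) If $G$ acts freely and minimally on the Cantor set $X$, then $C(X)\rtimes G$ is classifiable and stably finite, and its trace simplex is $M(X)$. Here $\cZ$-stability follows from Theorem \ref{thm:castle} and \cite{Ke}, and the UCT from \cite{Tu}.

(iii) Suppose in addition that $G$ is torsion-free and that $H_k(X)=0$ for $k\geq2$. Then the natural map $H_0(X)\to K_0(C(X)\rtimes G)$ is an isomorphism, and $K_1(C(X)\rtimes G)\cong H_1(X)$.
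\end{thm}

Part (iii) is the collapse of the spectral sequence $H_p(G;K_q(C(X)))\Rightarrow K_{p+q}(C(X)\rtimes G)$, which comes from the Baum--Connes isomorphism \cite{HK}; see also \cite{PY}.

\section{Connected models}
From now on $G$ is a nontrivial countable torsion-free amenable group. We begin with the two special groups that we need.

\begin{lem}\label{lem:groups}
There are a virtually polycyclic group $\tilde P$ with $H_1(\tilde P)=H_2(\tilde P)=0$ and a finite central subgroup $\Theta$ such that $P=\tilde P/\Theta$ is torsion-free of Hirsch length $n\geq5$. Moreover $P$ is a subgroup of a countable torsion-free elementary amenable group $G_\infty$ with $H_k(G_\infty)=0$ for all $k\geq1$.
\end{lem}
\begin{proof}
Write $A_5=F/R$ with $F$ free of rank two. The group $\Gamma=F/[R,R]$ is torsion-free \cite{Hi} and virtually $\Z^{61}$. Its second derived subgroup $\Gamma''$ maps onto $A_5$, so $\Gamma/\Gamma''$ is a quotient of the abelian group $R/[R,R]$. Hence $\Gamma'=\Gamma''$ is perfect. It has Hirsch length $59$. Let $\tilde P$ be the universal central extension of $\Gamma'$, and let $\Theta$ be the torsion subgroup of its finitely generated kernel. This proves the first assertion.

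Put $G_0=P$. Let $G_{j+1}$ be the semidirect product, by the shift, of the group of sequences $(g_i)_{i\in\Z}$ in $G_j$ that are trivial for $i\ll0$ and constant for $i\gg0$. It is countable, torsion-free and elementary amenable. Embed $G_j$ at the coordinate $0$, and let $G_\infty$ be the union of the groups $G_j$. Let $\psi(g)$ be the sequence equal to $g$ for $i\geq1$ and trivial elsewhere. Then $\psi$ is a homomorphism, and $g=t\psi(g)t^{-1}\psi(g)^{-1}$ for a generator $t$ of the shift and all $g\in G_j$. Thus $G_\infty$ is binate, and binate groups are acyclic \cite{Be}.
\end{proof}

We fix these groups. Three standard facts about virtually polycyclic groups will be used. The group $\tilde P$ is residually finite. The group $P$ is a Poincar\'e duality group of dimension $n$ \cite{Bi}, which is orientable because $P$ is perfect. Finally, $P$ is good in the sense of Serre \cite{Se}: for a finite abelian group $C$, the group $H^*(P;C)$ is the direct limit of $H^*(\Phi;C)$ over the finite quotients $\Phi$ of $P$.

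Let $Y$ be a $G$-space and $\cS$ an equivariant sheaf of abelian groups on $Y$. The sections of the Godement resolution form a complex $R\Gamma(Y,\cS)$ of $G$-modules. Let $\HH_k(\cS)$, for $k\in\Z$, be its hyperhomology. This is the homology of the direct sum total complex of its tensor product over $G$ with the bar resolution, where cohomological degree $q$ counts as degree $-q$. These groups have long exact sequences. They commute with direct limits of sheaves, since $Y$ is compact. Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
\HH_k\Bigl(\bigoplus_{g\in G}g_*\cS_0\Bigr)=H^{-k}(Y;\cS_0).
\end{equation}
For the constant sheaf $\Z$ we write $\HH_k(G,Y)$. We write $\tilde\HH_k(G,Y)$ for the hyperhomology of the cone $\tilde C(Y)$ of $\Z\to R\Gamma(Y,\Z)$. There is an exact sequence
\begin{equation}\label{eq:reduced}
H_k(G)\to\HH_k(G,Y)\to\tilde\HH_k(G,Y)\to H_{k-1}(G).
\end{equation}
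For the group $P$, Poincar\'e duality identifies $\HH_k(P,Y)$ with the equivariant cohomology $H^{n-k}_P(Y)$, and similarly for the reduced groups. Cohomology of compact spaces is always \v Cech cohomology.

\begin{lem}\label{lem:continua}
Let $N$ and $L$ be countable abelian groups, and let $u\in N$ be an element of infinite order such that $N/\Z u$ is torsion. There are continua $Z_1,Z_2$ with isometric $P$-actions and with $\tilde H^q(Z_i)=0$ for $q<n-1$ such that:

(i) $(\HH_0(P,Z_1),[1])\cong(N,u)$, and $\tilde\HH_k(P,Z_1)=0$ for $k=-1$ and for $k\geq1$.

(ii) $Z_2$ has a fixed point, $\tilde\HH_1(P,Z_2)\cong L$, and $\tilde\HH_k(P,Z_2)=0$ for all other $k\geq-1$.
\end{lem}
\begin{proof}
(i) Put $T=N/\Z u$. The homomorphism $N\to\Q$ with $u\mapsto1$ induces $\chi:T\to\Q/\Z$, and $N$ is the pullback of $\Q\to\Q/\Z$ along $\chi$. Write $T$ as an increasing union of finite subgroups $T_j$, and let $C_j$ be the dual of $T_j$. Then $\chi$ gives compatible elements of $C_j=H^n(P;C_j)$.

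By goodness there are a tower of finite quotients $\Phi_j$ of $P$ and compatible classes $\chi_j\in H^n(\Phi_j;C_j)$ that inflate to these elements. The homotopy fibres of the maps $\chi_j:B\Phi_j\to K(C_j,n)$ form a tower. Their homotopy groups are finite, so they have CW models with finite skeleta, and we may take the bonding maps to be cellular. Let $Z_1$ be the inverse limit of the universal covers of their $(n+2)$-skeleta. It is a continuum. The group $P$ acts on it through the compact group $\varprojlim\Phi_j$, so there is an invariant metric.

In degrees at most $n+1$, the $j$th cover has the cohomology of $K(C_j,n-1)$, with trivial action. The homology of this space is finite in positive degrees and vanishes in degree $n$. Hence $\tilde H^n(Z_1)=T$, and $\tilde H^q(Z_1)=0$ for all other $q\leq n+1$. Since $H^1(P;T)=0$, the reduced equivariant cohomology of $Z_1$ is also $T$ in degree $n$ and zero in all other degrees up to $n+1$. This proves the vanishing statements and gives an extension
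$$0\to H^n(P;\Z)=\Z\to H^n_P(Z_1)\to T\to0.$$
The map $H^n_P(Z_1)\to H^n_P(Z_1;\Q)=\Q$ induces a homomorphism $T\to\Q/\Z$. Up to sign, this is the transgression from $T=H^{n-1}(Z_1;\Q/\Z)$ to $H^n(P;\Q/\Z)=\Q/\Z$, which is $\chi$ by construction. Changing the sign of $\chi$ does not change the isomorphism class of $(N,u)$.

(ii) Choose a finite quotient $\Phi$ of $\tilde P$ into which $\Theta$ injects. The join $J$ of four copies of $\Phi$ is $2$-connected, and $\Theta$ acts freely on it. The Borel construction for the action of $P$ on $J/\Theta$ is equivalent to the one for the action of $\tilde P$ on $J$. So for $i\leq2$ we have $H^i_P(J/\Theta;L)=H^i(\tilde P;L)$. This is $L$ for $i=0$ and zero for $i=1,2$.

Take a pointed continuum $\Sigma$ whose only reduced cohomology is $L$, in degree $n-1$. To obtain one, write $L$ as a direct limit of finitely generated groups and take an inverse limit of finite wedges of spheres and Moore spaces. Put $Z_2=(J/\Theta)_+\wedge\Sigma$, with the trivial action on $\Sigma$. Then $\tilde H^q(Z_2)=H^{q-n+1}(J/\Theta;L)$, and the same formula holds equivariantly. This gives (ii).
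\end{proof}

For a $G$-space $Y$ with metric $\varrho$, put $\varrho_\infty(y,y')=\sup_g\varrho(gy,gy')$. We call $Y$ \emph{uniformly chained} if for each $\delta>0$ there is $l\geq1$ such that any two points are joined by a chain of $l$ steps, each of $\varrho_\infty$-length at most $\delta$.

\begin{pro}\label{pro:model}
Let $N,u,L$ be as in Lemma \ref{lem:continua}. Suppose that $G$ contains $P$, or that $N=\Z u$ and $L=0$. Then there is a free uniformly chained $G$-space $Y$ with
$$\HH_{-1}(G,Y)=0,\qquad(\HH_0(G,Y),[1])\cong(N,u),\qquad\HH_1(G,Y)\cong H_1(G)\oplus L,$$
and $\HH_k(G,Y)\cong H_k(G)$ for $k\geq2$.
\end{pro}
\begin{proof}
Consider the following pairs $(G_\alpha,Z_\alpha)$. For each $g\neq1$ take $(\langle g\rangle,S^3)$, where $g$ acts antipodally. If $G$ contains $P$, take also $(P,Z_1)$ and $(P,Z_2)$. Let $Y$ be the product of the coinduced spaces
$$\{y:G\to Z_\alpha\mid y(gh)=h^{-1}y(g)\text{ for }g\in G,\ h\in G_\alpha\},$$
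on which $G$ acts by left translation. The sphere attached to $g$ shows that $g$ has no fixed point. Given $\delta$, there are finitely many indices $\alpha$ and a number $\delta'>0$ such that $\varrho_\infty\leq\delta$ whenever all coordinates of these types are $\delta'$-close. Each $Z_\alpha$ is a continuum with an invariant metric. So we can form chains of bounded length coset by coset, and $Y$ is uniformly chained.

As a space, $Y$ is a product of continua indexed by the $G$-set $I=\coprod_\alpha G/G_\alpha$. Replacing one coordinate by a base point gives an idempotent on $H^*(Y)$. By connectedness it does not depend on the base point. These idempotents commute, and each class is fixed by almost all of them. They give a decomposition $H^*(Y)=\bigoplus_SH^*_S$ over the finite subsets $S$ of $I$, and $G$ permutes the summands. For nonempty $S$, the group $H^*_S$ is the reduced cohomology of the smash product of the factors in $S$.

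The stabilizer $G_S$ is torsion-free and virtually fixes each element of $S$. We combine the K\"unneth formula with Serre's theorem on cohomological dimension. If $S$ contains the index of a sphere, then $\mathrm{cd}\,G_S\leq1$ and $H^q_S=0$ for $q<3$. If $S$ contains two indices of type $P$, then $\mathrm{cd}\,G_S\leq n$ and $H^q_S=0$ for $q<2n-3$. In both cases
$$H_p(G_S;H^q_S)=0\quad\text{whenever }p-q\geq-1.$$

The projections $Y\to Z_i$ give a map $\bigoplus_{i=1,2}\mathrm{Ind}_P^G\tilde C(Z_i)\to\tilde C(Y)$. The cohomology of its cone is the sum of the groups $H^*_S$ just considered. Filtering the cone by its truncations and using Shapiro's lemma, we see that its hyperhomology vanishes in degrees $\geq-1$. Hence
$$\tilde\HH_k(G,Y)=\tilde\HH_k(P,Z_1)\oplus\tilde\HH_k(P,Z_2)\qquad(k\geq-1).$$
If the two factors of type $P$ are absent, the right side is zero.

Now compare the sequences \eqref{eq:reduced} for $P$ and for $G$. The fixed point of $Z_2$ lifts $L$ to $\HH_1(G,Y)$, which gives the splitting in degree one. The five lemma then gives $\HH_0(P,Z_1)\cong\HH_0(G,Y)$. The other assertions are immediate.
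\end{proof}

\section{Symbolic covers}
Fix $Y$ as in Proposition \ref{pro:model}. Choose a continuous surjection from a Cantor set $\cC_0$ onto $Y$. Put $\cC=\cC_0\times\mathcal L$, where $\mathcal L$ is another Cantor set whose elements we call \emph{labels}. Let $\pi:\cC\to Y$ be the resulting surjection, and let $G$ act on $\cC^G$ by $(gc)(h)=c(g^{-1}h)$. Define
$$W=\{c\in\cC^G: h\pi(c(h))\text{ does not depend on }h\}.$$
The common value defines an equivariant map $q:W\to Y$, so $W$ is free. We have $W=W_0\times\mathcal L^G$, where $W_0\subset\cC_0^G$ is defined in the same way.

A locally constant function on a closed subset of $\cC^G$ extends to $\cC^G$. The extension depends only on the coordinates in a finite set, which we call a \emph{window} for the function. A \emph{switch} is a pair $w,w'\in W$ that differ in only finitely many coordinates. It defines a homomorphism
$$\lambda_{w,w'}:H_0(W)\to\Z,\qquad[\xi]\mapsto\sum_{g\in G}\bigl(\xi(gw')-\xi(gw)\bigr),$$
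which we also call a switch.

\begin{pro}\label{pro:cover}
(i) $H_k(W)\cong\HH_k(G,Y)$ for $k\geq1$. The group $N=\HH_0(G,Y)$ embeds in $H_0(W)$ as the common kernel of all switches.

(ii) Every finitely generated subgroup of $H_0(W)$ lies in a finitely generated subgroup $B$ that is \emph{saturated}, in the sense that the switches generate $\mathrm{Hom}(B/(B\cap N),\Z)$.
\end{pro}
\begin{proof}
Let $\Lambda$ be $\Z$ or $\mathbb F_p$, and put $\cS_\Lambda=q_*\Lambda/\Lambda$. Since $W$ and the fibres of $q$ are zero-dimensional, $R\Gamma(Y,q_*\Lambda)$ is quasi-isomorphic to $C(W,\Lambda)$. Put $\pi_h(c)=h\pi(c)$. The fibre of $q$ over $y$ is $\prod_h\pi_h^{-1}(y)$.

Let $\cS^r\subset\cS_\Lambda$ be generated by the functions of at most $r$ coordinates. Looking at stalks, we find
$$\cS^r/\cS^{r-1}=\bigoplus_{S\subset G,\ |S|=r}\mathcal E_S,\qquad\mathcal E_S=\bigotimes_{h\in S}\bigl((\pi_h)_*\Lambda/\Lambda\bigr).$$
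The group $G$ permutes the sets $S$ freely. By \eqref{eq:shapiro}, the hyperhomology of this quotient vanishes in positive degrees. In degree zero it is $\bigoplus_S\Gamma(Y,\mathcal E_S)$, where $S$ runs over orbit representatives. It follows that $\HH_k(\cS_\Lambda)=0$ for $k\geq1$, and that $\HH_0(\cS_\Lambda)$ is the increasing union of the groups $\HH_0(\cS^r)$. For $\Lambda=\Z$, the long exact sequence gives the first assertion of (i). Since $\HH_{-1}(G,Y)=0$, it also gives
$$0\to N\to H_0(W)\to\HH_0(\cS_\Z)\to0.$$

Let $(w,w')$ be a switch over $y\in Y$. The differences $\xi(gw')-\xi(gw)$ define an equivariant map from $\cS_\Lambda$ to the direct sum over $g\in G$ of the skyscraper sheaves $\Lambda$ at $gy$. Indeed, locally a section has a finite window, so almost all of these differences vanish. By \eqref{eq:shapiro} we obtain a homomorphism $\HH_0(\cS_\Lambda)\to\Lambda$, which induces $\lambda_{w,w'}$.

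We claim that these homomorphisms separate the elements of $\HH_0(\cS_\Lambda)$. Let $z\neq0$, and take the least $r$ with $z\in\HH_0(\cS^r)$. Some component $z_S\in\Gamma(Y,\mathcal E_S)$ has a nonzero germ at some point $y$. This germ is a function on $\prod_{h\in S}\pi_h^{-1}(y)$ modulo functions of fewer variables, so one of its $r$-fold differences is nonzero. Thus we can choose $w\in q^{-1}(y)$ and an alternative symbol in $\pi_h^{-1}(y)$ for each $h\in S$ with the following property. If $w_{S'}$ uses the alternative symbols exactly on $S'\subset S$, then the alternating sum of the germ over the points $w_{S'}$ is nonzero. The combination $\sum_{S'}(-1)^{|S\setminus S'|}\lambda_{w,w_{S'}}$ kills $\cS^{r-1}$, and it kills the summands $\mathcal E_{S''}$ for which $S''$ is not a translate of $S$. Its value on $z$ is therefore this nonzero difference. This proves the claim, and hence (i).

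By (i), every subgroup of finite rank in $H_0(W)/N$ embeds in some $\Z^r$. So every finitely generated subgroup of $H_0(W)$ lies in a finitely generated group $B$ whose image in $H_0(W)/N$ is pure. Suppose that $B$ is not saturated. Then there are a prime $p$ and an element $b\in B\setminus(pB+N)$ on which all switches are divisible by $p$. By the claim, $b$ maps to zero in $\HH_0(\cS_{\mathbb F_p})$. The exact sequence $0\to\cS_\Z\xrightarrow{p}\cS_\Z\to\cS_{\mathbb F_p}\to0$ gives $b\in pH_0(W)+N$, which contradicts purity.
\end{proof}

By a \emph{neighbourhood} of $W$ we mean a set $W'=\bigcap_ggO$, where $O\subset\cC^G$ is clopen and contains $W$. The neighbourhoods form a directed family with intersection $W$, so $H_k(W)=\varinjlim H_k(W')$.

If $f:W\to W'$ is homotopic to the inclusion, then it extends to a map $W''\to W'$, on a smaller neighbourhood, that is homotopic to the inclusion. To see this, note that equivariant maps into $\cC^G$ correspond to continuous maps into $\cC$, and that nonempty closed subsets of a Cantor set are retracts. Extend first the maps of a chain of homotopies to $\cC^G$, starting with the identity. Then extend the homotopies to $\cC^G\times E$. By compactness they all send $W''\times E$ into $W'$ when $W''$ is small.

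For finite sets $S,F\subset G$ put $S^F=\{h:hF\subset S\}$.

\begin{lem}\label{lem:insert}
For each neighbourhood $W'$ there is a finite set $F\ni1$ with the following property. Let $(V_i,S_i)$ be a system of towers in $W$, and let $w_i\in W$. Then the towers extend to a system $(\tilde V_i,S_i)$ in a neighbourhood $W''\subset W'$, and there is a map $f:W''\to W'$, homotopic to the inclusion, such that:

(i) $f(x)$ agrees with $x$ outside the tiles of $x$;

(ii) $f(x)$ agrees with $w_i$ on $S_i^F$ for $x\in\tilde V_i$.
\end{lem}
\begin{proof}
Let $W'$ be defined by $O$, and let $F_1\ni1$ be a window for $O$. For a finite symmetric set $F_2\ni1$ and $\delta>0$, consider the configurations $c$ with
$$\varrho_\infty\bigl(\pi_h(c(h)),\pi_{hg}(c(hg))\bigr)\leq\delta\qquad(h\in G,\ g\in F_2).$$
They form closed invariant sets that decrease to $W$. So we can choose $F_2$ and $\delta$ such that all these configurations lie in $W'$. Let $l$ be the chain length for $\delta$, and put $F=F_2^lF_1^{-1}F_1$.

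Let $x\in V_i$ and $S'=S_i^{F_1^{-1}F_1}$. Choose a chain $q(x)=y_0,\dots,y_l=q(w_i)$. Define the depth of $h\in S'$ to be the largest $j\leq l$ with $hF_2^j\subset S'$, and give all other elements depth zero. The depths of $h$ and $hg$ differ by at most one for $g\in F_2$. Let $c$ equal $x$ at depth zero and $w_i$ at depth $l$. At each intermediate depth $j$ choose $c(h)\in\pi_h^{-1}(y_j)$. Then $c\in W'$, and $c$ agrees with $w_i$ on $S_i^F$.

Only finitely many translates of $F_1$ meet $S'$. So for all $x'\in W'$ near $x$, overwriting $x'$ by $c$ on $S'$ gives an element of $W'$. Partition $V_i$ into clopen pieces on each of which one $c$ works, and extend the pieces to clopen subsets of $\cC^G$. The disjointness of the levels and the validity of the overwriting are clopen conditions that hold on $W$. They therefore hold on a neighbourhood $W''$.

Define $f(x)$ by performing the translated overwriting in every tile of $x$. A translate of $F_1$ that meets an overwritten set lies inside the corresponding tile. Hence the overwritings in any collection of tiles can be performed together without leaving $W'$. Performing the one in $gS_i$ exactly when $e(g)=1$, for $e\in E$, gives a homotopy from the inclusion to $f$.
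\end{proof}

\begin{lem}\label{lem:bulk}
Let $W'$ be a neighbourhood and $\psi:W\to M(W)$ a locally constant map. Let $\Xi\subset C(W',\Z)$ be finite and $\eta>0$. Then there is $f:W\to W'$, homotopic to the inclusion, such that
$$\Bigl|\mu(\xi\circ f)-\int\psi(x)(\xi)\,d\mu(x)\Bigr|<\eta\qquad(\xi\in\Xi,\ \mu\in M(W)).$$
\end{lem}
\begin{proof}
Let $F_1$ be a common window for $\Xi$, and let $F$ be as in Lemma \ref{lem:insert}. Take a castle such that $\psi$ is constant on levels and $hF_1\subset S_i^F$ for all but a small proportion of the elements $h\in S_i$. Let $\nu_i$ be the average of $\psi$ over the levels of the $i$th tower. Put $A_i\xi(w)=|S_i|^{-1}\sum_{h\in S_i}\xi(h^{-1}w)$.

We have $\nu_i(\xi)=\nu_i(A_i\xi)$, and the functions $A_i\xi$ take finitely many values. So there are points $w_{ia}\in W$ and probability vectors $(p_{ia})_a$ with $\sum_ap_{ia}A_i\xi(w_{ia})=\nu_i(\xi)$ for all $\xi\in\Xi$. Split $V_i$ into sets $V_{ia}$ in these proportions by Lemma \ref{lem:round}(i), and insert $w_{ia}$ over $V_{ia}$ by Lemma \ref{lem:insert}. With errors as small as we wish, uniformly in $\mu$,
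$$\mu(\xi\circ f)\approx\sum_{i,a}|S_i|\mu(V_{ia})A_i\xi(w_{ia})\approx\sum_i|S_i|\mu(V_i)\nu_i(\xi)=\int\psi(x)(\xi)\,d\mu(x).\qedhere$$
\end{proof}

\section{Realization theorem}
A \emph{dense pairing} $(D,u,\Delta)$ consists of a countable abelian group $D$, an element $u\in D$, a nonempty metrizable Choquet simplex $\Delta$, and a homomorphism $D\to\Aff(\Delta)$ with dense range that sends $u$ to $1$. We write $\tau(d)$ for the value of $d\in D$ at $\tau\in\Delta$.

Fix a dense pairing and a countable abelian group $L$. Let $N\subset D$ consist of the elements that have a nonzero multiple in $\Z u$. Assume that Proposition \ref{pro:model} applies to $N,u,L$, and let $W$ be the resulting symbolic cover. We regard $N$ as a subgroup of both $D$ and $H_0(W)$. All elements of $\Delta$ and of $M(W)$ agree on $N$.

Let $D'\subset D$ be finitely generated and contain $u$. Since $D/N$ is torsion-free, we can write $D'=(D'\cap N)\oplus\Z d_1\oplus\dots\oplus\Z d_r$.

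\begin{Def}\label{def:adm}
A homomorphism $s:D'\to H_0(W)$ is \emph{admissible} if it is the identity on $D'\cap N$ and the following conditions hold.

(a) There are homomorphisms $\lambda_i:H_0(W)\to\Z$ that vanish on $N$ and satisfy $\lambda_i(sd_j)=\delta_{ij}$.

(b) There are a continuous affine map $\tau\mapsto\mu_\tau$ from $\Delta$ to $M(W)$, real linear combinations $\sigma_1,\dots,\sigma_r$ of invariant measures, and $\gamma>0$ such that
$$\mu_\tau(sd_j)=\tau(d_j),\qquad\sigma_i(sd_j)=\delta_{ij},\qquad\mu_\tau+\textstyle\sum_it_i\sigma_i\in M(W)\text{ whenever all }|t_i|\leq\gamma.$$
\end{Def}

An admissible map is injective by (a). For a locally constant map $\phi:W\to\Delta$ and $\mu\in M(W)$, let $\bar\phi(\mu)\in\Delta$ be the barycentre of $\phi_*\mu$.

\begin{lem}\label{lem:adm}
Let $\mathcal D\subset D'$ be finite and $\varepsilon>0$. There are an admissible map $s:D'\to H_0(W)$ and a locally constant map $\phi:W\to\Delta$ such that $|\mu(sd)-\bar\phi(\mu)(d)|<\varepsilon$ for all $d\in\mathcal D$ and $\mu\in M(W)$.
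\end{lem}
\begin{proof}
The case $r=0$ is trivial. Otherwise it suffices to obtain the bound $3\varepsilon$ for $d_1,\dots,d_r$, with $\varepsilon$ arbitrary.

Fix $m\in M(W_0)$ and $\tau_0\in\Delta$. Taking one level from each tower of a castle with large shapes, we find a clopen set $V\subset W_0$ with $0<\mu(V)<\varepsilon$ for all $\mu\in M(W_0)$. Choose $\kappa\in(0,1)$ so small that
$$v_i(\tau)=\frac{\tau(d_i)-\kappa\tau_0(d_i)}{1-\kappa}$$
is uniformly within $\varepsilon$ of $\tau(d_i)$. Note that $(1-\kappa)v_i(\tau)+\kappa v_i(\tau_0)=\tau(d_i)$. Put $\gamma=\kappa m(V)/(4r)$, and take $0<\delta<\min(\varepsilon,\gamma/2)$. By the theorem of Lazar and Lindenstrauss \cite{LL}, there are points $\tau_1,\dots,\tau_l\in\Delta$ and nonnegative functions $\psi_1,\dots,\psi_l\in\Aff(\Delta)$ with sum $1$ such that $\|v_i-\sum_jv_i(\tau_j)\psi_j\|<\delta$ for all $i$.

Identify $\mathcal L$ with $\{0,\dots,l\}\times\{0,1\}^r\times\mathcal L$. For $x\in W$, let $j(x)$ and $e_1(x),\dots,e_r(x)$ be the first components of the label of $x(1)$. Put $\phi(x)=\tau_{j(x)}$. Apply Lemma \ref{lem:round}(ii) on $W_0\times\{0,\dots,l\}^G$. It gives integer-valued functions $\xi_i$, independent of the remaining labels, whose integrals are within $\delta$ of those of $v_i\circ\phi-\frac12 1_V$ for every invariant measure. Define
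$$sd_i=[\xi_i+e_i1_V].$$
The bound $3\varepsilon$ follows. For (a), use the switch that changes $e_i$ from $0$ to $1$ at the identity, at a point lying over $V$.

Let $m_{j,e}$ be the product of $m$ with the point mass at a constant label configuration $(j,e,*)$. Let $m_j$ be its average over $e\in\{0,1\}^r$. Put
$$\mu^0_\tau=(1-\kappa)\sum_{j\geq1}\psi_j(\tau)m_j+\kappa m_0,\qquad\sigma_i=\frac{2}{m(V)}\,2^{-r}\sum_e(2e_i-1)m_{0,e}.$$
Then $\sigma_i$ has total mass zero, $\sigma_i(sd_j)=\delta_{ij}$, and $|\sigma_i|\leq2m_0/m(V)$. So $\mu^0_\tau+\sum_it_i\sigma_i\in M(W)$ whenever all $|t_i|\leq2\gamma$. Also $|\tau(d_i)-\mu^0_\tau(sd_i)|<2\delta<\gamma$. Therefore $\mu_\tau=\mu^0_\tau+\sum_i(\tau(d_i)-\mu^0_\tau(sd_i))\sigma_i$ satisfies (b).
\end{proof}

The next proposition is the inductive step. Its main point is that (i) holds exactly.

\begin{pro}\label{pro:step}
Let $s:D'\to H_0(W)$ be admissible, and let $B$ be a finitely generated saturated subgroup containing $s(D')$. Let $W'$ be a neighbourhood, and let $\iota:B\to H_0(W')$ be a homomorphism that lifts the inclusion $B\subset H_0(W)$ and sends $u$ to $[1]$. Let $\mathcal Q$ be a finite family of clopen subsets of $W'$ that meet $W$. Let $\mathcal D\subset D$ be finite and $\varepsilon>0$.

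Then there are a finitely generated group $D''\supset D'\cup\mathcal D$, a homomorphism $\theta:B\to D''$ with $\theta s=\mathrm{id}_{D'}$, an admissible map $s':D''\to H_0(W)$, and a map $f:W\to W'$ homotopic to the inclusion, such that:

(i) $f^*\iota=s'\theta$;

(ii) $\mu(f^{-1}Q)>0$ for all $Q\in\mathcal Q$ and $\mu\in M(W)$;

(iii) for each $\mu\in M(W)$ there is $\tau\in\Delta$ with $|\mu(s'd)-\tau(d)|<\varepsilon$ for all $d\in\mathcal D$.
\end{pro}
\begin{proof}
By Definition \ref{def:adm}(a), we can write $B=(B\cap N)\oplus\bigoplus_i\Z b_i$ with $b_i=sd_i$ for $i\leq r$. Represent $\iota b_i$ by a locally constant integer-valued function $\xi_i$ on $\cC^G$. Since $B$ is saturated, there are finitely many switches $(w_j,w'_j)$, $j\in J$, and integers $n_{ij}$ such that
\begin{equation}\label{eq:dual}
\sum_{j\in J}n_{lj}\,\lambda_{w_j,w'_j}(b_i)=\delta_{il}.
\end{equation}
Enlarge the list by the reversed switches $(w_{\bar j},w'_{\bar j})=(w'_j,w_j)$. For each $Q\in\mathcal Q$, add also a trivial switch $(w,w)$ with $w\in Q\cap W$. Let $J'$ index the enlarged list.

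Let $F_1\ni1$ be a common window for the functions $\xi_i$, the members of $\mathcal Q$ and the set defining $W'$. Let $\Omega$ be a finite set that contains $F_1$ and every translate $hF_1$ that meets a coordinate where some $w_j$ and $w'_j$ differ. Put $S=\Omega F$, with $F$ as in Lemma \ref{lem:insert} for $W'$.

\emph{Step 1: reserving switches.} Let $\zeta>0$. Choose a castle in $W$ such that each shape contains $|J'|$ disjoint translates of $S$, which together occupy a proportion less than $\zeta$ of it. These translates give a system of towers $(V_j,S)$, $j\in J'$. Its levels have total measure less than $\zeta$, and $\mu(V_j)$ is bounded away from zero on $M(W)$.

Insert $w_j$ over $V_j$ by Lemma \ref{lem:insert}. We obtain $f_0:W''\to W'$ such that $f_0(x)$ agrees with $w_j$ on $\Omega$ for $x\in\tilde V_j$. After shrinking $W''$, there is $\kappa>0$ with $\mu(\tilde V_j)>\kappa$ for all $j$ and all $\mu\in M(W'')$.

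For $\mu\in M(W)$ we have $|\mu(\xi_i\circ f_0)-\mu(b_i)|\leq2\|\xi_i\|\,|F_1|\,\zeta$. Take $\mu_\tau,\sigma_i,\gamma$ as in Definition \ref{def:adm}(b). If $\zeta$ is small, the matrix $(\sigma_i(\xi_l\circ f_0))_{i,l\leq r}$ is close to the identity, and $\mu_\tau(\xi_i\circ f_0)$ is uniformly close to $\tau(d_i)$ for $i\leq r$. Solving a linear system then gives a continuous affine family $\nu_\tau=\mu_\tau+\sum_it_i(\tau)\sigma_i\in M(W)$ with
$$\nu_\tau(\xi_i\circ f_0)=\tau(d_i)\qquad(i\leq r).$$
We fix such a $\zeta$. Then we fix $\eta\in(0,\varepsilon)$ with $3\eta\sum_{i,j}|n_{ij}|<\kappa$.

\emph{Step 2: an approximate solution.} Let $\theta$ be the identity on $B\cap N$, and put $\theta b_i=d_i$ for $i\leq r$. For $i>r$, use density to choose $\theta b_i\in D$ with $|\tau(\theta b_i)-\nu_\tau(\xi_i\circ f_0)|<\eta$ for all $\tau$. This inequality then holds for every $i$, and $\theta s=\mathrm{id}_{D'}$.

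Let $D''$ be generated by $\theta(B)$ and $\mathcal D$. Apply Lemma \ref{lem:adm}, with tolerance $\eta$, to $\mathcal D$ together with the elements $\theta b_i$. This gives $s'$ and $\phi$, and (iii) holds. Apply Lemma \ref{lem:bulk} to $W''$, the map $x\mapsto\nu_{\phi(x)}$ and the functions $\xi_i\circ f_0$. This gives $f_1:W\to W''$. For every $\mu\in M(W)$, consecutive terms in the list
$$\mu(s'\theta b_i),\qquad\bar\phi(\mu)(\theta b_i),\qquad\nu_{\bar\phi(\mu)}(\xi_i\circ f_0),\qquad\mu(\xi_i\circ f_0\circ f_1)$$
differ by less than $\eta$. So the errors $a_i=s'\theta b_i-[\xi_i\circ f_0\circ f_1]\in H_0(W)$ satisfy $|\mu(a_i)|<3\eta$.

\emph{Step 3: exact correction.} For $j\in J$, the class $\sum_ln_{lj}a_l$ has integral less than $\kappa$ in absolute value for every $\mu\in M(W)$. By Lemma \ref{lem:round}(iii), there are clopen sets $U_j\subset f_1^{-1}\tilde V_j$ and $U_{\bar j}\subset f_1^{-1}\tilde V_{\bar j}$ with
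$$\sum_ln_{lj}a_l=[U_j]-[U_{\bar j}].$$
For the trivial switches put $U_j=\emptyset$. Define $f(x)$ from $f_0f_1(x)$ by replacing $gw_j$ with $gw'_j$ on $g\Omega$ whenever $j\in J'$ and $g^{-1}x\in U_j$.

These sets $g\Omega$ are pairwise disjoint, and a translate of $F_1$ that meets a changed coordinate lies in one of them. So any collection of the replacements gives an element of $W'$. As in Lemma \ref{lem:insert}, it follows that $f$ is homotopic to $f_0f_1$, and hence to the inclusion. For the same reason,
$$\xi_i(f(x))-\xi_i(f_0f_1(x))=\sum_{j\in J'}\sum_{g\in G}1_{U_j}(g^{-1}x)\bigl(\xi_i(gw'_j)-\xi_i(gw_j)\bigr).$$
By \eqref{eq:dual}, the class of the right side is
$$\sum_{j\in J}\lambda_{w_j,w'_j}(b_i)\bigl([U_j]-[U_{\bar j}]\bigr)=a_i.$$
Thus $f^*\iota b_i=s'\theta b_i$. On $B\cap N$, both $f^*\iota$ and $s'\theta$ are the identity, the former by Lemma \ref{lem:homotopy}. This proves (i).

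If $j$ indexes the trivial switch attached to $Q$, then $f$ maps $f_1^{-1}\tilde V_j$ into $Q$. This proves (ii).
\end{proof}

\begin{thm}\label{thm:real}
Let $G$ be a nontrivial countable torsion-free amenable group, $(D,u,\Delta)$ a dense pairing, and $L$ a countable abelian group. Suppose that $G$ contains $P$, or that $D/\Z u$ is torsion-free and $L=0$. Then there is a free minimal action of $G$ on the Cantor set $X$ such that
$$(H_0(X),[1],M(X))\cong(D,u,\Delta)$$
as dense pairings, $H_1(X)\cong H_1(G)\oplus L$, and $H_k(X)\cong H_k(G)$ for $k\geq2$.
\end{thm}
\begin{proof}
Choose finite sets $\mathcal D_k$ that increase to $D$. Start with $D_1=\Z u$ and the inclusion $s_1$. We construct neighbourhoods $X_1\supset X_2\supset\cdots$ with intersection $W$, and maps $f_k:X_{k+1}\to X_k$ homotopic to the inclusions. When $X_k$ has been chosen, we fix an enumeration of its clopen subsets.

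At stage $k$ we are given an admissible map $s_k:D_k\to H_0(W)$. If $k>1$, we are also given $f_{k-1}:W\to X_{k-1}$, which we extend to a neighbourhood as in Section 4. For each $j<k$, pull back the first $k$ clopen subsets of $X_j$ by $f_j\cdots f_{k-1}$. Extend the resulting sets to a finite family $\mathcal P_k$ of clopen subsets of $\cC^G$. Choose a finitely generated saturated group $B_k$ containing $s_k(D_k)$ and the classes $[Q\cap W]$ for $Q\in\mathcal P_k$.

The group $B_k$ is finitely presented and $H_0(W)=\varinjlim H_0(W')$. So, by this and by compactness, every sufficiently small neighbourhood $X_k$ has the following properties. The last two are required only for $k>1$.
\begin{enumerate}
\item The inclusion of $B_k$ lifts to $\iota_k:B_k\to H_0(X_k)$, with $\iota_ku=[1]$ and $\iota_k[Q\cap W]=[Q\cap X_k]$ for $Q\in\mathcal P_k$.
\item Each $Q\in\mathcal P_k$ that misses $W$ also misses $X_k$.
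\item The map $f_{k-1}:X_k\to X_{k-1}$ is defined and homotopic to the inclusion, and $f_{k-1}^*\iota_{k-1}=\iota_ks_k\theta_{k-1}$.
\item For each $\mu\in M(X_k)$ there is $\tau\in\Delta$ with $|\mu(\iota_ks_kd)-\tau(d)|<1/k$ for all $d\in\mathcal D_k$.
\end{enumerate}
Here (3) and (4) come from (i) and (iii) of Proposition \ref{pro:step} at the previous stage. Fix such an $X_k$ inside the $k$th term of a cofinal sequence of neighbourhoods. Apply Proposition \ref{pro:step} to $s_k,B_k,X_k,\iota_k$, the members of $\mathcal P_k$ that meet $W$, the set $\mathcal D_{k+1}$ and $\varepsilon=1/(k+1)$. It gives $D_{k+1},\theta_k,s_{k+1}$ and $f_k$. This completes the induction.

Put $X=\varprojlim(X_k,f_k)$, with projections $p_k$. It is nonempty, compact, metrizable and zero-dimensional. Each $g\neq1$ has no fixed point in $W$, hence none in some $X_k$. So $X$ is free. By Lemma \ref{lem:homotopy}, for $i\geq1$ we have
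$$H_i(X)=\varinjlim H_i(X_k)=H_i(W).$$
Propositions \ref{pro:cover} and \ref{pro:model} now give the stated higher homology.

By (3) and $\theta_ks_k=\mathrm{id}$, the maps $p_k^*\iota_ks_k$ combine to a homomorphism $\beta:D\to H_0(X)$ with $\beta u=[1]$. If $\beta d=0$, then $\iota_ks_kd=0$ for large $k$. Restricting to $W$ gives $s_kd=0$, so $d=0$. Every clopen subset $U$ of $X$ has the form $p_k^{-1}(Q\cap X_k)$ for some $k$ and some $Q\in\mathcal P_k$. By (1) and (3),
$$[U]=\beta(\theta_k[Q\cap W]).$$
Thus $\beta$ is an isomorphism.

Suppose that $U$ is nonempty. Then $Q$ meets $W$, by (2). Let $\mu_\tau$ be the family attached to $s_{k+1}$ in Definition \ref{def:adm}. By Proposition \ref{pro:step}(i) and (ii),
$$\tau(\beta^{-1}[U])=\mu_\tau(s_{k+1}\theta_k[Q\cap W])=\mu_\tau(f_k^{-1}Q)>0.$$
Hence each $\tau\in\Delta$ defines an invariant probability measure on $X$ with full support. The resulting map $\Delta\to M(X)$ is continuous and affine. It is injective because $D$ has dense image in $\Aff(\Delta)$. If $\mu\in M(X)$, then (4) and the compactness of $\Delta$ give $\tau\in\Delta$ with $\mu\circ\beta=\tau$. So the map is also surjective.

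By amenability, every nonempty closed invariant subset of $X$ carries an invariant measure. All invariant measures have full support, so $X$ is minimal. An infinite minimal system has no isolated points, and therefore $X$ is the Cantor set.
\end{proof}

\begin{thm}\label{thm:main}
Let $G_\infty$ be the group in Lemma \ref{lem:groups}. For a $C^*$-algebra $A$ the following are equivalent.

(i) $A\cong C(X)\rtimes G_\infty$ for a free minimal action of $G_\infty$ on the Cantor set $X$.

(ii) $A\cong C(X)\rtimes G$ for a free minimal action of some countable amenable group $G$ on the Cantor set $X$.

(iii) $A$ is unital, simple, separable, nuclear, $\cZ$-stable and stably finite, has real rank zero, and satisfies the UCT.
\end{thm}
\begin{proof}
Clearly (i) implies (ii). Assume (ii). By Theorem \ref{thm:known}(ii), $A$ is classifiable and stably finite. Integrals of locally constant real functions are dense in $\Aff(M(X))$, so $K_0(A)$ has dense image there by Lemma \ref{lem:round}(ii). Theorem \ref{thm:known}(i) gives real rank zero.

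Assume (iii). Then $(K_0(A),[1],T(A))$ is a dense pairing. Apply Theorem \ref{thm:real} to it, with $G=G_\infty$ and $L=K_1(A)$. Since $G_\infty$ is acyclic, we get $H_1(X)\cong K_1(A)$ and $H_k(X)=0$ for $k\geq2$. By Theorem \ref{thm:known}(ii) and (iii), the algebra $C(X)\rtimes G_\infty$ is classifiable and has the same invariant as $A$. Theorem \ref{thm:known}(i) gives (i).
\end{proof}

\begin{cor}\label{cor:oe}
Let $G$ be a nontrivial countable torsion-free amenable group. Let $(D,D^+,u)$ be a countable non-cyclic simple dimension group with order unit and without nonzero infinitesimals. Then some free minimal action of $G$ on the Cantor set has $(D_m,D_m^+,[1])\cong(D,D^+,u)$.
\end{cor}
\begin{proof}
The state space $\Delta$ of $(D,u)$ is a metrizable Choquet simplex, and $D$ is a dense subgroup of $\Aff(\Delta)$ with the strict order \cite{Ef}. Consider $D\oplus\Z$ with unit $(u,1)$, paired with $\Delta$ through the first coordinate. Its quotient by $\Z(u,1)$ is isomorphic to $D$, hence torsion-free. Apply Theorem \ref{thm:real} with $L=0$. Then $D_m\cong D$. By minimality and Lemma \ref{lem:round}(iv), $D_m$ has the strict order.
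\end{proof}

\section{Examples}\label{sec:ex}
\begin{ex}
Every infinite-dimensional unital simple AF algebra satisfies Theorem \ref{thm:main}(iii). So does every infinite-dimensional unital simple AH algebra of real rank zero with no dimension growth. All of them are therefore crossed products of Cantor minimal $G_\infty$-systems.

For an irrational number $\theta$, take $D=\Z+\Z\theta\subset\R$ and $u=1$. The choice $L=0$ gives the Effros--Shen AF algebra. The choice $L=\Z$ gives the algebra of the Denjoy system considered in \cite{N}, and $L=\Z^2$ gives the irrational rotation algebra $A_\theta$. Here the unit is not divisible by any integer greater than one. A free action of a finite group on the Cantor set has a clopen fundamental domain, so no group with torsion can produce these algebras by a free Cantor action.
\end{ex}

\begin{ex}
Let $u=(1,1,\dots)\in\prod_p\Z/p\Z$, where $p$ runs over the primes. Let $D$ consist of the elements that have a nonzero multiple in $\Z u$. Its torsion subgroup is $\bigoplus_p\Z/p\Z$, with quotient $\Q$. This extension does not split, because $D$ has no nonzero divisible subgroup. Theorem \ref{thm:real} gives a uniquely ergodic $G_\infty$-system whose crossed product has $K_0=D$ and any prescribed countable group $K_1$.
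\end{ex}

We finish with the fundamental groups $\mathcal F(\mathcal R)$ of \cite{N} and $\mathcal F(A)$ of \cite{NW}.

\begin{ex}
Let $G$ be any nontrivial countable torsion-free amenable group, and let $\theta$ be transcendental. By Corollary \ref{cor:oe}, there is a uniquely ergodic free minimal Cantor $G$-system with $D_m=\Z+\Z\theta$. It is shown in \cite{N} that each element of $\mathcal F(\mathcal R)$ multiplies this subgroup of $\R$ onto itself. Hence $\mathcal F(\mathcal R)=\{1\}$. The measurable fundamental group of the same action is $\R_+^\times$, by \cite{CFW}.
\end{ex}

\begin{ex}
Every countable subgroup $\Lambda$ of $\R_+^\times$ is $\mathcal F(C(X)\rtimes G_\infty)$ for a uniquely ergodic system whose crossed product is AF. We use a classical device for constructing abelian groups with few automorphisms.

Let $V$ be the integral group ring of $\Lambda$, with basis $[\lambda]$. List as $V_i$ the subgroups $V\oplus0$, $0\oplus V$ and $\{(v,[\lambda]v):v\in V\}$, $\lambda\in\Lambda$, of $V\oplus V$. Choose distinct primes $p_i$, and put $D=\sum_i\Z[1/p_i]V_i$. The infinitely $p_i$-divisible elements of $D$ span $\Q V_i$, so every automorphism of $D$ preserves these subspaces. It is therefore multiplication by a unit of $\Q[\Lambda]$, that is, by $t[\lambda]$ with $t\in\Q^\times$ and $\lambda\in\Lambda$. Since $D$ is not divisible by any prime, $t=\pm1$.

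Put $u=([1],0)$, and let $\tau(v,v')$ be the image of $v$ under $[\lambda]\mapsto\lambda$. With the strict order defined by $\tau$, the group $D$ is a simple dimension group. Its order automorphisms scale $\tau$ by exactly the elements of $\Lambda$. By Elliott's classification, the corresponding AF algebra $A$ has $\mathcal F(A)=\Lambda$. Theorem \ref{thm:main} gives $A\cong C(X)\rtimes G_\infty$.
\end{ex}

\end{document}
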